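\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\kg}{\kappa^{\mathrm{G}}}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Counting statistics of random matrices with independent entries:\\ all cumulants up to the constant term}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the eigenvalue counting statistics of an $n\times n$ matrix with i.i.d.\ complex entries. The entries have a smooth density, and only their first two moments are required to be Gaussian. For any finite number of bulk domains of finite perimeter, we determine every joint cumulant up to an error of order $n^{-1/2}$. It equals the corresponding Ginibre cumulant, except that the means and covariances are shifted by explicit constants proportional to the fourth cumulant of the entries. In particular, up to these two shifts, Charlier's expansion for disk counting statistics is universal coefficient by coefficient through the constant term. We also treat arbitrary bounded measurable test functions, and obtain bulk universality with the optimal rate $n^{-1}$. The proof compares the correlation functions of the two ensembles to all orders in $n^{-1/2}$.
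\end{abstract}

\section{Introduction and statement of results}
Consider the random matrix $X=n^{-1/2}(\chi_{ab})_{a,b=1}^n$, where the $\chi_{ab}$ are independent copies of a complex random variable $\chi$ such that
\begin{align}\label{mom}
\E\chi=\E\chi^2=0,\qquad \E|\chi|^2=1,\qquad \E|\chi|^p<\infty\quad\text{for all }p.
\end{align}
We assume that $\chi$ has a density $\rho\in C^\infty(\C)$ satisfying
\begin{align}\label{smooth}
\E\,\big|\partial^\beta\rho(\chi)/\rho(\chi)\big|^p<\infty\qquad\text{for all }p\text{ and all multi-indices }\beta.
\end{align}
This holds, for example, if $\log\rho$ is a polynomial, or if $\chi$ has an independent Gaussian component. We write $\kk:=\E|\chi|^4-2>-1$ for the fourth cumulant of $\chi$. Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $X$, and set
\[
N(U):=\#\{i:\lambda_i\in U\},\qquad L(f):=\sum_{i=1}^nf(\lambda_i),\qquad D_r:=\{z\in\C:|z|<r\}.
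\]
Our aim is to find the large $n$ behavior of all Taylor coefficients of $\log\E\exp(\sum_iu_iN(U_i))$, that is, of all joint cumulants of the counts.

\medskip For Gaussian $\chi$ the eigenvalues form the Ginibre point process, which is determinantal, and the answer is known in great detail. For a fixed smooth domain in the bulk, the even cumulants are of order $\sqrt n$ and the odd cumulants beyond the first are bounded; Charles and Estienne \cite{CE} proved a complete expansion for each of them. For disks, the first terms of the moment generating function were found in \cite{Letal,FL}, and Charlier \cite{Ch} obtained an expansion $\exp(C_1n+C_2\sqrt n+C_3+C_4/\sqrt n+\cdots)$ for any finite number of concentric disks. The leading term of the variance is known for general random normal matrices \cite{MMO}. These results rely on the determinantal structure.

\medskip Without this structure much less is available. Tao and Vu \cite{TV} proved a central limit theorem for counts in small disks when four moments of $\chi$ are Gaussian. Cipolloni, Erd\H{o}s and Schr\"oder \cite{CES} proved a central limit theorem for $L(f)$ with $f\in H^{2+\delta}$, and Maltsev and Osman \cite{MO} proved universality of the local bulk statistics. For a fixed smooth domain, Cipolloni, Erd\H{o}s and Kolupaiev \cite{CEK} recently showed that $\operatorname{Var}N(U)\le n^{1-1/40+\epsilon}$, and pointed out that the true order should be $\sqrt n$. An almost optimal upper bound for disks, outside a sparse set of centers, was then given by Lachi\`eze-Rey \cite{LR}.

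\medskip The higher cumulants raise a difficulty that is absent from the variance and from the central limit theorem. The $j$-th cumulant is a combination of products of central moments, which can be as large as $n^{j/4}$. To reach its constant term one therefore needs a relative precision that increases indefinitely with $j$. No universality estimate with a fixed polynomial rate provides this.

\medskip We write $\kappa$ for joint cumulants, and $\kg$, $\E^{\mathrm G}$ for cumulants and expectations in the Ginibre ensemble. Given functions $f_1,\dots,f_j$ and a subset $I$ of $J:=\{1,\dots,j\}$, we denote by $L_I$ the list $(L(f_i))_{i\in I}$. Let $\theta$ be the area of the $n^{-1/2}$-neighborhood of $\bigcup_i\operatorname{supp}f_i$, and let
\[
\omega:=\max_i\ \sup_{|y|\le n^{-1/2}}\int_\C|f_i(z+y)-f_i(z)|\,d^2z .
\]
Our main result is the following.

\begin{theorem}\label{main}
Assume \eqref{mom}--\eqref{smooth}, and fix $j\ge1$ and $\varrho\in(0,1)$. As $n\to+\infty$, uniformly over all measurable $f_1,\dots,f_j:\C\to[-1,1]$ that vanish outside $D_\varrho$,
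\begin{align}\label{general}
\kappa(L_J)=\kg(L_J)+\frac{\kk}{2}\bigg[\kg\big(L_J,L(|z|^4-2|z|^2)\big)+\sum_{\emptyset\ne I\subsetneq J}\kg\big(L_I,L(|z|^2)\big)\,\kg\big(L_{J\setminus I},L(|z|^2)\big)\bigg]+\bigO\Big(\frac{\theta}{\sqrt n}\Big),
\end{align}
and the quantity in square brackets is $\bigO(\theta)$. Moreover,
\begin{align}\label{simple}
\kappa(L_J)=\kg(L_J)+\bigO(n^{-1/2}+\omega)+\begin{cases}
\frac{\kk}{\pi}\int f_1(z)(1-2|z|^2)\,d^2z,&\text{if }j=1,\\[1mm]
\frac{\kk}{\pi^2}\int f_1\,d^2z\int f_2\,d^2z,&\text{if }j=2,\\[1mm]
0,&\text{if }j\ge3.
\end{cases}
\end{align}
\end{theorem}

Thus every cumulant of every bounded linear statistic in the bulk stays within $\bigO(1)$ of its Ginibre value. Theorem \ref{main} will be deduced from a comparison that holds to all orders. A \emph{bulk observable of degree $k$} is a function of the form
\[
F=\sum_{r=0}^k\ \sum_{i_1,\dots,i_r\text{ distinct}}F_r(\lambda_{i_1},\dots,\lambda_{i_r}),
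\]
where the $F_r$ are measurable, vanish outside $D_\varrho^r$, and satisfy $|F_r|\le1$. Define the centered power sums $\ell_{ab}:=\sum_i\lambda_i^a\bar\lambda_i^b-n\delta_{ab}/(a+1)$.

\begin{theorem}\label{allorders}
Assume \eqref{mom}--\eqref{smooth}, and fix $k,D$ and $\varrho\in(0,1)$. There is a smooth function $\Phi=\Phi_n$ of a bounded number of the $\ell_{ab}$, bounded in $L^1$ of the Ginibre ensemble, such that
\begin{align}\label{ao}
\E F=\E^{\mathrm G}[F\,\Phi(\ell)]+\bigO(n^{-D})
\end{align}
uniformly over all bulk observables $F$ of degree $k$.
\end{theorem}

The function $\Phi$ is described in \eqref{Phi}. To state the consequences of Theorem \ref{main}, let $\mathcal F(x,s):=\log(1+\frac{s-1}2\operatorname{erfc}x)$ and $\mathcal G:=\partial_x\mathcal F$, as in \cite{Ch}.

\begin{corollary}\label{coro}
Assume \eqref{mom}--\eqref{smooth}.
\begin{itemize}
\item[(a)] (General domains.) Let $U_1,\dots,U_j\subset D_\varrho$ be fixed sets of finite perimeter. Then \eqref{simple} holds for $f_i=\mathbf 1_{U_i}$ with error $\bigO(n^{-1/2})$. In particular, if $U\subset D_\varrho$ is a smooth domain, then the cumulants of $N(U)$ of order at least $3$ have the Ginibre expansion of \cite{CE} through the constant term, and
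\[
\operatorname{Var}N(U)=\frac{|\partial U|}{2\pi^{3/2}}\sqrt n+\frac{\kk\,|U|^2}{\pi^2}+\bigO(n^{-1/2}).
\]
\item[(b)] (Disks.) Fix $0<r_1<\dots<r_p<1$. Every partial derivative at $u=0$ of
\[
\log\E\Big[\prod_{i=1}^pe^{u_iN(D_{r_i})}\Big]-\big(C_1n+C_2\sqrt n+C_3\big)
\]
is $\bigO(n^{-1/2})$, where
\begin{align*}
C_1&=\sum_ir_i^2u_i,\qquad C_2=\sum_i\sqrt2\,r_i\int_0^{\infty}\big(\mathcal F(x,e^{u_i})+\mathcal F(x,e^{-u_i})\big)dx,\\
C_3&=\sum_i\bigg\{-\frac{u_i}2+4\int_0^\infty x\big(\mathcal F(x,e^{u_i})-\mathcal F(x,e^{-u_i})\big)dx+\int_{\R}\mathcal G(x,e^{u_i})\frac{5x^2-1}3dx\bigg\}\\
&\quad+\kk\sum_ir_i^2(1-r_i^2)u_i+\frac\kk2\Big(\sum_ir_i^2u_i\Big)^2 .
\end{align*}
\item[(c)] (Local statistics.) If the $f_i$ in Theorem \ref{main} are supported in disks of radius $\bigO(n^{-1/2})$, then $\kappa(L_J)=\kg(L_J)+\bigO(n^{-1})$. This rate cannot be improved when $\kk\ne0$.
\item[(d)] (Test functions in $H^1$.) If $f\in H^1\cap L^\infty$ is real and compactly supported in $D_1$, then $L(f)-\E L(f)$ converges in law to a centered Gaussian variable of variance $\frac1{4\pi}\int|\nabla f|^2+\frac{\kk}{\pi^2}(\int f)^2$.
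\end{itemize}
\end{corollary}

\begin{remark}
For smooth $f$, the two corrections in \eqref{simple} agree with those found in \cite{CES}. Part (b) shows that, when $\kk\neq0$, the counts in different disks have a covariance of order $1$, in contrast with the ensembles of \cite{Ch}. Fourth cumulant corrections to Hermitian local statistics were studied in \cite{EGP}.
\end{remark}

\begin{remark}
Our estimates concern cumulants of any fixed order. We do not prove that the expansion in (b) holds for fixed $u\ne0$, as it does in the Gaussian case \cite{Ch}. We also do not treat the edge, real entries, or laws without a smooth density. The upper bound of \cite{CEK} covers real entries and much less regular densities.
\end{remark}

\begin{proof}[Proof of Corollary \ref{coro}]
Sets of finite perimeter have $\omega=\bigO(n^{-1/2})$. Hence (a) and (b) follow from \eqref{simple} and the Ginibre expansions of \cite[Theorem 1.6]{CE} and \cite[Theorem 1.1]{Ch}. (In the bulk, the cumulants of the finite and infinite Ginibre processes differ by exponentially small amounts.) In (c) we have $\theta=\bigO(n^{-1})$, so \eqref{general} gives the bound. The last assertion of Lemma \ref{mixed} below shows that the bound is attained for $j=1$.

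For (d), we have $\omega\to0$ and $\kg(L(f),L(f))\le\frac1{4\pi}\int|\nabla f|^2+o(1)$. By \eqref{simple}, $\limsup\operatorname{Var}L(f)\le C\|f\|_{H^1}^2$. Apply this to the difference between $f$ and a mollification of $f$, and apply \cite{CES} to the mollification.
\end{proof}

\subsection*{Outline of the proof of Theorem \ref{main}}
By the reverse heat flow of \cite{EPRSY}, we may assume that $X=\sqrt{1-t}\,A+\sqrt t\,G$, where $G$ is a Ginibre matrix and $t=n^{-\delta}$. We show that averaging a bulk observable over $G$ produces a function of $A$ whose derivatives are bounded by a power of $n$ that does not grow with their order. This step uses the integral formula of \cite{MO}, but needs only an upper bound for it.

The averaged observable is invariant under unitary conjugation. We then interpolate between the law of $A$ and the Gaussian law, in the manner of Lindeberg. The third and fourth order terms are not small, and the main point is to evaluate them. Making a bounded number of rows and columns Gaussian costs only $n^{-1/2}$ and creates a unitary symmetry. This symmetry turns the interpolation into a differential equation that can be solved to all orders. Finally, the resulting weight is analyzed in the Ginibre ensemble.

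We use the following known facts. Throughout, $|B|^2:=B^*B$.

\begin{lemma}\label{schur}
(Partial Schur decomposition, from \cite{MO}.) If an $n\times n$ random matrix has density $p$, then its $k$-point correlation function at $z=(z_1,\dots,z_k)$ equals
\[
\prod_{a<b}|z_a-z_b|^2\prod_{a=1}^k\frac{\pi^{n-a}}{(n-a)!}\ \E_U\int p\left(U\begin{pmatrix}\operatorname{diag}(z)+W_1&W_2\\0&X'\end{pmatrix}U^*\right)\prod_{a=1}^k|\det(X'-z_a)|^2\,dW_1dW_2dX',
\]
where $U$ is a Haar unitary and $W_1$ is strictly upper triangular.
\end{lemma}

\begin{lemma}\label{dual}
(Duality, from \cite{Gr}.) Let $Z$ and $Q$ be $m\times m$ and $k\times k$ matrices of independent standard complex Gaussians, and let $q_1,\dots,q_k$ be the eigenvalues of $Q^*Q$. For every $m\times m$ matrix $B$ and $\tau>0$,
\[
\E|\det(B+\sqrt\tau Z)|^{2k}=\E\prod_{i=1}^k\det(|B|^2+\tau q_i).
\]
\end{lemma}

\begin{lemma}\label{local}
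(A consequence of the local law \cite{AEK,CES}.) Let $A$ have i.i.d.\ entries $n^{-1/2}\chi'$, where $\chi'$ satisfies \eqref{mom} uniformly in $n$. For $\varrho<1$ there is $c>0$ such that, for every $D$, with probability $1-\bigO(n^{-D})$,
\[
n^{-1}\Tr(|A-z|^2+\eta^2)^{-1}\ge c/\eta\qquad\text{for all }|z|\le\varrho,\ n^{-1/2}\le\eta\le1.
\]
\end{lemma}

\begin{lemma}\label{gin}
(See \cite{HKPV,RV}.) A Ginibre matrix is unitarily equivalent to $\Lambda+\Delta$, where $\Lambda$ lists its eigenvalues in uniformly random order, and $\Delta$ is an independent strictly upper triangular matrix of independent complex Gaussians of variance $1/n$. The set $\{n|\lambda_i|^2\}$ has the law of independent Gamma variables with parameters $1,\dots,n$. Each $\ell_{ab}$ has all moments bounded in $n$.
\end{lemma}

\section{Proof of Theorem \ref{main}}
In this section $c$ and $C$ are positive constants that may vary from line to line, and $D$ is an arbitrarily large fixed number. A polynomial or a linear combination is called \emph{bounded} if its degree, number of terms and coefficients are bounded uniformly in $n$ and in the parameters $s,t$ below.

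For a word $p$ in $A,A^*$, let $\tau_p:=\lim n^{-1}\E^{\mathrm G}\Tr p$ and $Y_p:=\Tr p(A,A^*)-n\tau_p$. Two combinations of these centered traces play a special role:
\[
S:=\Tr AA^*-n,\qquad T:=\Tr(AA^*)^2-4\Tr AA^*+2n .
\]
Let $\kk'$ be a parameter in a compact subset of $(-1,\infty)$. For $s\in[0,1]$, set $v_s:=1+s\kk'$ and
\begin{align}\label{Psi}
\Psi_s(S,T):=v_s^{-1/2}\exp\Big(\frac{s\kk'}{2v_s}S^2+\frac{s\kk'}2T-\frac{s^2\kk'^2}4\Big).
\end{align}
Let $M:=M'\sqrt{\log n}$, where $M'$ is a large constant, and let $\Omega:=\{|S|,|T|\le2M\}$. Put $\varphi:=\varphi_0(S/M)\varphi_0(T/M)$, where $\varphi_0$ is smooth and $\mathbf 1_{[-1,1]}\le\varphi_0\le\mathbf 1_{[-2,2]}$. On $\Omega$ we have $\Psi_s^{\pm1}\le n^C$.

\subsection{Estimates for the Ginibre ensemble}

\begin{lemma}\label{mixed}
Let $f_1,\dots,f_j$ be as in Theorem \ref{main}. Let $h_1,\dots,h_m$ be taken from a fixed finite list of real polynomials in $z,\bar z$, where $1\le m\le n^{1/10}$. Then
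\begin{align}\label{mixedbd}
\big|\kg\big(L_J,L(h_1),\dots,L(h_m)\big)\big|\le(Cm)^{Cm}\,\theta\,n^{1-m}.
\end{align}
If $j\ge2$, the same bound holds with $\omega+n^{-1}$ in place of $\theta$. If $j=m=1$, the cumulant equals $-\frac1{4\pi}\int f_1\Delta h_1\,d^2z+\bigO(\theta/n)$.
\end{lemma}

\begin{proof}
Let $g_1,\dots,g_r$ be the list $f_1,\dots,f_j,h_1,\dots,h_m$. The Ginibre process is determinantal with the projection kernel
\[
K(z,w)=\frac n\pi e^{-\frac n2(|z|^2+|w|^2)}\sum_{i<n}\frac{(nz\bar w)^i}{i!}.
\]
Write $\delta_iK:=[g_i,K]$. Suppose first that the $g_i$ are bounded. After tilting by $\exp\sum u_iL(g_i)$, the kernel becomes the orthogonal projection $K_u$ onto $e^{\sum u_ig_i/2}\operatorname{Ran}K$. The tilted covariance of $L(g_1)$ and $L(g_2)$ is $-\frac12\Tr(\delta_1K_u\,\delta_2K_u)$, and
\begin{align}\label{Kprime}
\partial_{u_i}K_u=\tfrac12[\delta_iK_u,K_u].
\end{align}
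Differentiate the covariance in $u_3,\dots,u_r$. Since the $\delta_i$ are commuting derivations, the joint cumulant is a sum of at most $(Cr)^{Cr}$ terms, with coefficients of modulus at most $1$, of the form
\begin{align}\label{cycle}
\int_{\C^r}\prod_{a=1}^rK(z_a,z_{a+1})\prod_{i=1}^r\big(g_i(z_{a_i})-g_i(z_{a_i+1})\big)\prod_a d^2z_a,\qquad z_{r+1}:=z_1.
\end{align}
This identity extends to polynomial $g_i$ by approximation.

Let $K_\infty$ be the kernel with the sum extended to all $i\ge0$. Both kernels are bounded by $\frac n\pi e^{-n(|z|-|w|)^2/2}$, and they differ by $\bigO(e^{-cn})$ when $|z|,|w|\le(1+\varrho)/2$. The factor containing $f_1$ forces one of the $z_a$ to lie in $D_\varrho$. Hence replacing $K$ by $K_\infty$ changes \eqref{cycle} by at most $(Cn)^{Cr}e^{-cn/r}$, which is negligible. Call the resulting sum $\kappa_\infty(g_1,\dots,g_r)$. It is multilinear. It is also symmetric, being a limit of cumulants as the number of points tends to infinity with the weight fixed.

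We claim that $\kappa_\infty$ vanishes if one of the $h_i$ is affine. Constants clearly give zero, so by symmetry we may assume that $g_r=az+\bar a\bar z$. If $r=2$, the claim holds because $|K_\infty(z,w)|$ depends only on $|z-w|$. Suppose that $r\ge3$. From $K_\infty zK_\infty=zK_\infty$ and its adjoint we get
\[
\tfrac12[\delta_rK_\infty,K_\infty]=[g,K_\infty],\qquad g:=\tfrac12(\bar a\bar z-az).
\]
Thus the last application of \eqref{Kprime} multiplies each cyclic integrand by $\sum_a(g(z_a)-g(z_{a+1}))=0$. This proves the claim.

Now split $f_1$ into its restrictions to the squares of a grid of mesh $n^{-1/2}$. At most $Cn\theta$ squares contribute. For each square, subtract from every $h_i$ its affine Taylor polynomial at the center. On the support of the integrand one of the $z_a$ lies in the square. Each factor containing an $h_i$ is therefore at most $Cd^2(1+d)^C$, where $d:=n^{-1/2}+\sum_a|z_a-z_{a+1}|$. Since $|K_\infty(z,w)|=\frac n\pi e^{-n|z-w|^2/2}$, each square contributes at most $(Cr)^{Cr}n^{-m}$. This gives \eqref{mixedbd}.

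If $j\ge2$, keep the factor containing $f_2$ and sum over the squares before integrating. The rest of the bound is translation invariant, and $\int|f_2(z+y)-f_2(z)|d^2z\le(1+\sqrt n|y|)\omega$. This gives the second assertion. Finally, for $j=m=1$ we have $\kappa_\infty=\frac n\pi\int f_1(h_1-e^{\Delta/4n}h_1)\,d^2z$.
\end{proof}

In the next lemma, $Y$ is a real vector of bounded dimension. Its first two coordinates are $S(A)$ and $T(A)$, and the others are real and imaginary parts of centered traces of $A$. We write $\ell$ for a sufficiently long real vector that starts with $\ell_{11},\ell_{22}$ and continues with real and imaginary parts of other $\ell_{ab}$.

\begin{lemma}\label{wick}
Let $A,G$ be independent Ginibre matrices, let $t\in[0,1]$, and let $\Lambda$ and $\ell$ refer to the eigenvalues of $\sqrt{1-t}\,A+\sqrt t\,G$.
\begin{itemize}
\item[(a)] On the event $\|\Lambda\|\le2$, the cumulants of $Y$ of order $m\ge2$ given $\Lambda$ are at most $(Cm)^{Cm}n^{2-m}$.
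\item[(b)] For fixed $m\ge3$, these cumulants are $n^{2-m}$ times bounded polynomials in $\ell$. The conditional covariance equals its mean $\Sigma=\bigO(1)$ plus $n^{-1}$ times a bounded polynomial in $\ell$.
\item[(c)] $\mathfrak m(\ell):=\E[Y\,|\,\Lambda]$ is a bounded polynomial in $\ell$, and
\begin{align}\label{means}
\mathfrak m_1=(1-t)\ell_{11}+\mathrm{const},\qquad \mathfrak m_2=(1-t)^2\big(\ell_{22}-2(1+\tfrac1n)\ell_{11}\big)+\mathrm{const}.
\end{align}
\end{itemize}
The case $t=1$ gives the unconditional cumulants of $Y$.
\end{lemma}

\begin{proof}
Put $X=\sqrt{1-t}A+\sqrt tG$. Then $A=\sqrt{1-t}X+\sqrt tG'$, where $G'$ is a Ginibre matrix independent of $X$. By Lemma \ref{gin}, $A$ is unitarily equivalent to $\sqrt{1-t}\,\Lambda+\Xi$. Here $\Xi$ is independent of $\Lambda$ and has independent Gaussian entries, of variance $1/n$ above the diagonal and $t/n$ elsewhere.

By Wick's formula, a conditional cumulant of $m$ traces is a sum over at most $(Cm)^{Cm}$ connected ribbon graphs with $m$ vertices. A graph with $e$ edges and $\mathsf f$ faces contributes $n^{-e}$ times a sum over one index $i$ per face. Each face carries a monomial in $\lambda_i,\bar\lambda_i$. Each edge carries a factor $1$ or $t$, according to the order of the two adjacent indices. Euler's formula gives $\mathsf f-e\le2-m$, which proves (a).

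The order of the eigenvalues is uniformly random, so the conditional cumulants are symmetric functions of them, and we may average over all orders. For fixed $m$, the result is $n^{2-m}$ times a bounded polynomial in the normalized power sums $\delta_{ab}/(a+1)+\ell_{ab}/n$. This gives (b). For $m=1$ it gives a constant plus a bounded polynomial in $\ell$. The constant is bounded, because $\E Y=\bigO(1)$ and $\ell$ has bounded moments.

For \eqref{means}, note that the variances in row $i$ and column $i$ of $\Xi$ add up to $1+t-(1-t)/n$, for every $i$. Therefore
\[
\E[\Tr(AA^*)^2\,|\,\Lambda]=(1-t)^2\ell_{22}+2(1-t)\big(1+t-\tfrac{1-t}n\big)\ell_{11}+\mathrm{const},
\]
while $\E[\Tr AA^*\,|\,\Lambda]=(1-t)\ell_{11}+\mathrm{const}$.
\end{proof}

We need to pass from identities for polynomials to identities for functions such as $\varphi\Psi_s$. Call a function on $\R^d$ \emph{regular} if it is a sum of boundedly many terms
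\[
q(y)\int e^{i(\xi_1y_1+\xi_2y_2)}\,d\mu(\xi),
\]
where $q$ is a monomial of bounded degree and $\int(1+|\xi|)^pd|\mu|\le C_pn^C$ for every $p$. The function $\varphi\Psi_s$ is regular. Call a random vector \emph{light} if its coordinates have $L^p$ norms at most $C_pn^C$ for every $p$, and its first two coordinates have $L^N$ norms at most $C\sqrt N$ for $N\le n^c$.

\begin{lemma}\label{transfer}
(a) Let $Y,Y'$ be light, and let $F$ be a random variable with $\|F\|_2\le n^C$. Suppose that
\[
\E[Fq(Y)]=\sum_\beta a_\beta\,\E\,\partial^\beta q(Y')\qquad\text{for all polynomials }q,
\]
where $|a_\beta|\le n^{C-c|\beta|}$ for $|\beta|\le n^c$. Then for every $D$ there is $m_0$ such that, for regular $\psi$,
\[
\E[F\psi(Y)]=\sum_{|\beta|\le m_0}a_\beta\,\E\,\partial^\beta\psi(Y')+\bigO(n^{-D}).
\]
(b) Let $Y$ be centered, and let $Z$ be a centered Gaussian vector with bounded covariance. Suppose that their cumulants of order $m$ differ by at most $n^{-cm}$ for $2\le m\le n^c$. Then $Y$ is light, and (a) applies with $F=1$ and $Y'=Z$. The series $\sum a_\beta\zeta^\beta$ is the exponential of the difference of the two cumulant generating series.
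\end{lemma}

\begin{proof}
(a) Frequencies $|\xi|>n^{c/4}$ contribute $\bigO(n^{-D})$ to both sides. So we may take $\psi=q(y)e^{ix}$, with $x=\xi_1y_1+\xi_2y_2$ and $|\xi|\le n^{c/4}$. Let $e_N$ be the Taylor polynomial of degree $N$ of $e^{ix}$, and let $N_0:=\lfloor n^c/8\rfloor$. At $y=Y$ or $y=Y'$, and for $N\le N_0$,
\[
\|e^{ix}-e_N\|_4\le\big(C|\xi|/\sqrt{N+1}\big)^{N+1}.
\]
This is at most $2^{-N}$ if $N\ge N_0/2$, and it is always at most $e^{Cn^{c/2}}$.

Apply the hypothesis to $qe_{N_0}$. The terms with $|\beta|\le m_0$ give the stated sum, up to an exponentially small error. A term with $m_0<|\beta|\le N_0/2$ is at most $n^C(Cn^{-3c/4})^{|\beta|}$. For $|\beta|>N_0/2$ there is an additional factor $e^{Cn^{c/2}}$, which is harmless. Taking $m_0$ large proves (a).

(b) The identity for polynomials is the relation between moments and cumulants. The bounds on $a_\beta$ and on the moments follow from Cauchy's estimate for the exponential of the truncated cumulant series, on polydisks of radii $n^{c'}$ and $\sqrt N$ respectively, with $c'$ small.
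\end{proof}

By Lemmas \ref{wick} and \ref{transfer}(b), the vector $(S,T)$ is light in the Ginibre ensemble. Also, $nS+n^2$ is a Gamma variable with parameter $n^2$, so $\E^{\mathrm G}e^{xS}\le e^{(1+o(1))x^2/2}$ for $|x|\le\log n$. Since $s\kk'/v_s\le1-c$, these two properties and H\"older's inequality show that, for some $p>1$,
\begin{align}\label{tails}
\mathbb P^{\mathrm G}\big(\max(|S|,|T|)\ge M\big)\le Cn^{-cM'^2},\qquad \E^{\mathrm G}\big[\mathbf 1_\Omega\Psi_s^p\big]\le C .
\end{align}
Here $c$ and $p$ do not depend on $M'$.

\subsection{Invariant functions of a matrix with independent entries}
Let $\chi'$ satisfy \eqref{mom} uniformly in $n$, with law $\nu$ and fourth cumulant $\kk'$. Let $\gamma$ be the standard complex Gaussian law. We denote by $\E_s$ the expectation under which the variables $\sqrt nA_{ab}$ are i.i.d.\ with law $\nu_s:=s\nu+(1-s)\gamma$.

Write $\partial_{ab}:=\partial/\partial A_{ab}$ and $\bar\partial_{ab}:=\partial/\partial\bar A_{ab}$, and let $\partial^\alpha$ denote a product of $|\alpha|$ such derivatives. A smooth function $H$ is \emph{invariant} if $H(UAU^*)=H(A)$ for all unitary $U$. It is \emph{tame}, with exponent $\mathfrak b$, if
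\begin{align}\label{tame}
|\partial^\alpha H(A)|\le C_\alpha n^{\mathfrak b}(1+\|A\|)^{C_\alpha}\qquad\text{for all }\alpha\text{ and }A.
\end{align}
For centered independent entries with our moment bounds, the moment method gives $\E\Tr(AA^*)^m\le C_mn$. Hence every derivative of a tame function has expectation $\bigO(n^{\mathfrak b+1})$ under each of the laws that occur below.

\begin{proposition}\label{compare}
Fix $\mathfrak b$ and $D$, and let $M'$ be large enough. There is a bounded polynomial $Q$ in the centered traces such that, for every invariant $H$ that is tame with exponent $\mathfrak b$,
\[
\E_1H=\E_0\big[H\varphi\Psi_1(1+n^{-1/2}Q)\big]+\bigO(n^{-D}).
\]
The bound \eqref{tame} is needed only for $|\alpha|\le K_0$, where $K_0$ depends only on $\mathfrak b$, $D$ and the range of $\kk'$.
\end{proposition}

We first record a one-entry expansion. Let $\mu$ be a signed measure on $\C$ with finite moments, and let $\sum c_\beta\zeta^\beta$ be the ratio of the formal moment generating functions of $\mu$ and $\nu_s$. If the entry $e$ is integrated against $\mu$ instead of $\nu_s$, then $\E_sH$ becomes
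\begin{align}\label{taylor}
\sum_{|\beta|\le K}c_\beta\,n^{-|\beta|/2}\,\E_s\partial_e^\beta H+\bigO(n^{\mathfrak b+1-K/2}).
\end{align}
Here $\partial_e^\beta$ is a monomial in $\partial_e,\bar\partial_e$. Indeed, the formula is exact for polynomials of degree $K$ in that entry, and Taylor's theorem bounds the remainder. It can be applied to a bounded number of entries at once.

Let $H$ be invariant and tame, and put $H_\alpha:=\E_s\partial^\alpha H$. This number does not change when the indices in $\alpha$ are relabeled. We write $x=\bigO_H(n^{-a})$ if, for every $D$,
\[
x=n^{-a}\sum_\alpha c_\alpha H_\alpha+\bigO(n^{-D}),
\]
with a bounded linear combination that does not depend on $H$. An index $i$ is \emph{unbalanced} in $\alpha$ if $\partial^\alpha$ is not invariant under conjugation by the diagonal unitaries that act only on the $i$-th coordinate. Let $u(\alpha)$ be the number of unbalanced indices.

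Finally, consider the matrices of operators $\nabla^1:=(\partial_{ba})_{a,b}$ and $\nabla^*:=(\bar\partial_{ab})_{a,b}$. An \emph{invariant operator} is a bounded polynomial in the operators $n^{-|p|}\Tr p(\nabla^1,\nabla^*)$, where $p$ is a word of length $|p|\ge1$. Such an operator preserves invariance, and it preserves tameness with the same exponent.

\begin{lemma}\label{calculus}
\begin{itemize}
\item[(a)] Let $\E'$ be obtained from $\E_s$ by making Gaussian all entries in a bounded number of rows and columns. Then $\E'\partial^\alpha H=H_\alpha+\bigO_H(n^{-1/2})$.
\item[(b)] $H_\alpha=\bigO_H(n^{-u(\alpha)/2})$.
\item[(c)] $H_\alpha=\E_s[\mathcal DH]+\bigO(n^{-D})$ for an invariant operator $\mathcal D$ that does not depend on $H$. It has no constant term if $|\alpha|\geq1$.
\item[(d)] Let $Z$ be a polynomial of bounded degree in $A,\bar A$ that is invariant under conjugation by permutation matrices. If $\E_s|Z|^2=\bigO(n^{-2a})$, then $\E_s[ZH]=\bigO_H(n^{-a})$.
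\end{itemize}
\end{lemma}

\begin{proof}
(a) Write $\gamma=\nu_s+(\gamma-\nu_s)$ for each of the $\bigO(n)$ modified entries, and expand to order $m_0$ in the differences. Each difference gains a factor $n^{-3/2}$, because two moments match. The remainder is therefore $\bigO(n^{\mathfrak b+1-m_0/2})$. By \eqref{taylor}, up to $\bigO(n^{-D})$,
\begin{align}\label{swap}
\E'\partial^\alpha H-H_\alpha=\sum_{m=1}^{m_0}\ \sum_{\{e_1,\dots,e_m\}}\ \sum_{3\le|\beta_l|\le K}\ \prod_{l=1}^m\frac{c_{\beta_l}}{n^{|\beta_l|/2}}\ \E_s\,\partial_{e_1}^{\beta_1}\cdots\partial_{e_m}^{\beta_m}\partial^\alpha H,
\end{align}
where the $e_l$ are modified entries. The $m$-th term is $\bigO_H(n^{-m/2})$.

(b) We show by induction on $r$ that $H_\alpha=\bigO_H(n^{-\min(u(\alpha),r)/2})$ for all $\alpha$. The case $r=0$ is trivial. Suppose that $u(\alpha)\ge r+1$, choose an unbalanced index $i$, and make row $i$ and column $i$ Gaussian. By phase invariance, $\E'\partial^\alpha H=0$, so \eqref{swap} is an expansion of $-H_\alpha$.

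Call $e_l$ \emph{old} if both of its indices occur in $\alpha$, and \emph{new} otherwise. The terms with $m_1$ new and $m_2$ old entries have total weight $\bigO(n^{-(m_1+3m_2)/2})$. A new entry cannot balance any index of $\alpha$ other than $i$. Hence at least $r-m_2$ indices remain unbalanced. By the induction hypothesis, these terms are $\bigO_H(n^{-(r+m_1+2m_2)/2})$, and $m_1+m_2\ge1$.

(c) Write $\partial^\alpha=\prod_{l=1}^d\nabla^{\epsilon_l}_{a_lb_l}$, with $\epsilon_l\in\{1,*\}$. Let $\mathcal I$ be a set of $2d$ indices that contains those of $\alpha$, and make the rows and columns in $\mathcal I$ Gaussian. The law $\E'$ is invariant under conjugation by the unitary group of $\C^{\mathcal I}$. So is the tensor $\E'\prod_l\nabla^{\epsilon_l}_{a_lb_l}H$, with indices in $\mathcal I$.

By Schur--Weyl duality, this tensor equals $\sum_{\sigma\in S_d}c_\sigma\prod_l\mathbf 1(b_l=a_{\sigma(l)})$. The coefficient $c_\sigma$ is its value at distinct $a_l=i_l$ and $b_l=i_{\sigma(l)}$. Applying (a) to both sides, we obtain
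\begin{align}\label{SW}
H_\alpha=\sum_{\sigma:\ b_l=a_{\sigma(l)}\ \forall l}\E_s\prod_{l=1}^d\nabla^{\epsilon_l}_{i_li_{\sigma(l)}}H+\bigO_H(n^{-1/2}),\qquad i_1,\dots,i_d\text{ distinct}.
\end{align}
Averaging over all $n^d$ tuples $(i_1,\dots,i_d)$ changes the main term by $\bigO_H(n^{-1})$ and turns it into $\E_s[\mathcal DH]$. Now apply the same argument to the error, and repeat $\lceil2(D+\mathfrak b+1)\rceil$ times. No step lowers the order of a derivative.

(d) Expand $Z$ in products of orthonormal polynomials of the individual entries, and group the products into orbits under relabeling. An orbit that involves $w$ indices has at least $cn^w$ and at most $n^w$ elements. They share one coefficient, which is therefore $\bigO(n^{-a-w/2})$.

Nonconstant orthonormal polynomials have mean zero. Hence, by \eqref{taylor}, the orbit contributes a bounded combination of terms $n^{-a+(w-|\alpha|)/2}H_\alpha$, where $\alpha$ involves exactly $w$ indices. A balanced index occurs at least twice in $\alpha$, so $2|\alpha|\ge2w-u(\alpha)$. The claim follows from (b).
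\end{proof}

\begin{lemma}\label{ode}
We have $\partial_s\E_sH=\E_s[H\,\partial_s\log\Psi_s]+\bigO_H(n^{-1/2})$.
\end{lemma}

\begin{proof}
The derivative $\partial_s\E_sH$ is the sum over all entries $e$ of \eqref{taylor} with $\mu=\nu-\gamma$. Only $|\beta|\ge3$ occurs. The diagonal entries and the terms with $|\beta|\ge5$ contribute $\bigO_H(n^{-1/2})$. For off-diagonal $e$ and $|\beta|\in\{3,4\}$, both indices are unbalanced unless $\partial_e^\beta=\partial_e^2\bar\partial_e^2$, in which case $c_\beta=\kk'/4$. By Lemma \ref{calculus}(b),
\begin{align}\label{step1}
\partial_s\E_sH=\frac{\kk'}4\E_s\partial_{12}^2\bar\partial_{12}^2H+\bigO_H(n^{-1/2})=\frac{\kk'}2(H_{\mathrm p}+H_{\mathrm c})+\bigO_H(n^{-1/2}),
\end{align}
where
\[
H_{\mathrm p}:=\E_s\partial_{12}\bar\partial_{12}\partial_{34}\bar\partial_{34}H,\qquad H_{\mathrm c}:=\E_s\bar\partial_{12}\partial_{32}\bar\partial_{34}\partial_{14}H.
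\]
The second equality in \eqref{step1} is \eqref{SW}. Four permutations contribute to it: two products of transpositions and two $4$-cycles.

Put $y_{ab}:=|A_{ab}|^2-1/n$. With sums over distinct $a,b,c,d$, define
\[
T^\circ:=\sum A_{ab}\bar A_{cb}A_{cd}\bar A_{ad},\qquad S^\circ:=\sum y_{ab}y_{cd}.
\]
In \eqref{taylor}, multiplication by $A_e$ acts as $n^{-1}\bar\partial_e$ plus higher order terms. Thus $\E_s[T^\circ H]=H_{\mathrm c}+\bigO_H(n^{-1/2})$.

Multiplication by $y_e$ acts as $\sum_{|\beta|\ge1}c_\beta n^{-1-|\beta|/2}\partial_e^\beta$, and the coefficient $c_\beta$ of $\partial_e\bar\partial_e$ is $v_s$. In $\E_s[S^\circ H]$, the term with derivatives $\beta,\beta'$ has weight $n^{2-(|\beta|+|\beta'|)/2}$. The terms of total order $2$ have four unbalanced indices. Those of total order $3$ or $4$ have at least two, except for $v_s^2H_{\mathrm p}$. Hence $\E_s[S^\circ H]=v_s^2H_{\mathrm p}+\bigO_H(n^{-1/2})$.

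We claim that, in $L^2(\E_s)$,
\begin{align}\label{ST}
S^\circ=S^2-v_s+\bigO(n^{-1/2}),\qquad T^\circ=T-s\kk'+\bigO(n^{-1/2}).
\end{align}
For the first formula, note that $\sum_ey_e^2=v_s+\bigO(n^{-1})$. The other omitted terms are $\bigO(n^3)$ centered products of size $n^{-2}$, each correlated with $\bigO(1)$ others.

For the second, expand $\Tr(AA^*)^2$. The terms with $a=c$ add up to
\[
n+2S+\sum_a\Big(\sum_by_{ab}\Big)^2=n+2S+v_s+\bigO(n^{-1/2}),
\]
and so do those with $b=d$. The terms with both coincidences add up to $v_s+1+\bigO(n^{-1})$. The remaining terms with a repeated index contribute $\bigO(n^{-1/2})$, as before. This proves \eqref{ST}.

By Lemma \ref{calculus}(d), we may substitute \eqref{ST} in \eqref{step1}. It remains to note that
\[
\partial_s\log\Psi_s=\frac{\kk'}2\Big(\frac{S^2-v_s}{v_s^2}+T-s\kk'\Big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{compare}]
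By Lemma \ref{calculus}(c), the error in Lemma \ref{ode} equals $n^{-1/2}\E_s[\mathcal D_sH]+\bigO(n^{-D})$ for an invariant operator $\mathcal D_s$. Let $H$ be invariant, tame and supported in $\Omega$, and put $\mathcal A_sH:=\Psi_s\mathcal D_s(H/\Psi_s)$. Applying Lemma \ref{ode} to $H/\Psi_s$ gives
\[
\partial_s\E_s[H/\Psi_s]=n^{-1/2}\E_s[(\mathcal A_sH)/\Psi_s]+\bigO(n^{-D}).
\]
The function $\mathcal A_sH$ is again invariant, tame and supported in $\Omega$. A fixed number of applications of these operators costs only a power of $\log n$ in \eqref{tame}. Iterating a bounded number of times, we get
\begin{align}\label{dyson}
\E_s[H/\Psi_s]=\sum_{m=0}^{m_0}n^{-m/2}\int_{0<s_m<\dots<s_1<s}\E_0[\mathcal A_{s_m}\cdots\mathcal A_{s_1}H]\,ds_1\cdots ds_m+\bigO(n^{-D}).
\end{align}

We now integrate by parts under $\E_0$. The transpose of $\mathcal A_s$ is $\Psi_s^{-1}\mathcal D_s^\dagger\Psi_s$, where $\mathcal D_s^\dagger$ is obtained from $\mathcal D_s$ by the substitutions
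\[
n^{-1}\nabla^1\mapsto A^*-n^{-1}\nabla^1,\qquad n^{-1}\nabla^*\mapsto A-n^{-1}\nabla^*.
\]
We claim that this transpose preserves the class $\mathcal P$ of bounded polynomials in the centered traces. It suffices to consider $\mathcal D=n^{-|p|}\Tr p(\nabla^1,\nabla^*)$.

Apply $\mathcal D^\dagger$ to $\psi(Y)$, where $\psi\in\Psi_s\mathcal P$, and consider a term in which $r$ letters act as derivatives. A derivative that hits $\psi$ inserts a word into an existing trace. A derivative that hits a matrix factor splits one trace or merges two. So the term is $n^{-r}\partial^\beta\psi(Y)$ times a product of at most $1+r-|\beta|$ traces, each of the form $n\tau_{p'}+Y_{p'}$. If $|\beta|\ge1$, it lies in $\Psi_s\mathcal P$. The terms with $\beta=0$ add up to $\psi\cdot\mathcal D^\dagger1$. Here $\mathcal D^\dagger1$ is a fixed multiple of $n$ plus an element of $\mathcal P$, and the multiple vanishes because $\E_0\mathcal D^\dagger1=0$. This proves the claim.

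Replacing $H$ by $H\Psi_s$ in \eqref{dyson}, we conclude that
\begin{align}\label{supp}
\E_sH=\E_0\big[H\Psi_s(1+n^{-1/2}Q_s)\big]+\bigO(n^{-D}),\qquad Q_s\in\mathcal P,
\end{align}
for every tame invariant $H$ supported in $\Omega$.

It remains to show that $1-\varphi$ is negligible under $\E_1$. By \eqref{step1} and Lemma \ref{calculus}(c), $\partial_s\E_s\varphi=\E_s[\mathcal D\varphi]+\bigO(n^{-D})$, where $\mathcal D$ has no constant term. The function $\mathcal D\varphi$ is supported where $M\le\max(|S|,|T|)\le2M$. By \eqref{supp}, \eqref{tails} and H\"older's inequality, its expectation is $\bigO(n^{-cM'^2}+n^{-D})$. Since $1-\E_0\varphi=\bigO(n^{-cM'^2})$, we can make $1-\E_1\varphi$ smaller than any given power of $n$ by choosing $M'$ large. Applying \eqref{supp} to $H\varphi$ finishes the proof. All expansions used were of an order determined by $\mathfrak b$, $D$ and $M'$, which gives the assertion about $K_0$.
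\end{proof}

\subsection{Smoothing by a Gaussian component}
The next lemma is a version of the reverse heat flow of \cite{EPRSY}.

\begin{lemma}\label{reverse}
Fix $K$, and let $g\sim\gamma$. For all small $t>0$ there is a random variable $\chi'$, independent of $g$ and satisfying \eqref{mom} uniformly in $t$, such that the density $\rho_t$ of $\sqrt{1-t}\,\chi'+\sqrt t\,g$ satisfies $\int(1+|x|)^4|\rho-\rho_t|\,d^2x=\bigO(t^K)$.
\end{lemma}

\begin{proof}
Let $\mathcal L$ be the forward generator of the Ornstein--Uhlenbeck flow, normalized so that $e^{\sigma\mathcal L}$, with $\sigma=-\log(1-t)$, maps the law of $\chi'$ to that of $\sqrt{1-t}\chi'+\sqrt tg$. Put $\tilde\rho:=\sum_{m<K}(-\sigma\mathcal L)^m\rho/m!$. This function has the same moments of order at most $2$ as $\rho$. By Taylor's formula, $e^{\sigma\mathcal L}\tilde\rho=\rho+\bigO(t^K)$ in every polynomially weighted $L^1$ space.

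By \eqref{smooth}, $\tilde\rho=\rho(1+tZ)$ with $Z$ bounded in every $L^p(\rho)$. So the negative part of $\tilde\rho$ has weighted mass $\bigO(t^p)$ for every $p$. Discard it and normalize. Then restore the first two moments by a real affine map at distance $\bigO(t^p)$ from the identity. After the Gaussian convolution, these operations change the density by $\bigO(t^{p-1})$.
\end{proof}

Let $n^{-1/4}\le t\le1$ and $y_0:=c_0t^2$, where $c_0\in(0,1)$ is fixed. Call a deterministic matrix $B$ \emph{good} if
\[
h_B(z):=\frac tn\Tr(|B-z|^2+y_0)^{-1}\ge\frac32\qquad\text{for all }|z|\le\varrho.
\]
Let $R_k(z;B)$ be the $k$-point correlation function of $B+\sqrt t\,G$.

\begin{lemma}\label{kr}
For good $B$, $z\in D_\varrho^k$ and $n\ge n_0(k,|\alpha|)$, the derivatives in the entries of $B$ satisfy
\[
|\partial^\alpha R_k(z;B)|\le n^{k^2+k}\Big(\frac{2+\|B\|}t\Big)^{C_{k,|\alpha|}} .
\]
\end{lemma}

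\begin{proof}
Put $\tau:=t/n$. The function $R_k$ extends to an entire function when $(B,\bar B)$ is replaced by $(B_1,\bar B_2)$ in the Gaussian density. Take $B_i=B+P_i$, where $P_1,P_2$ are supported on the $r\le|\alpha|$ entries that occur in $\alpha$, and $\|P_i\|^2\le y_0/2$. By Cauchy's estimate, it suffices to prove the stated bound for this extension. We write $\mathcal C$ for any quantity of the form $((2+\|B\|)/t)^{C_{k,r}}$.

Apply Lemma \ref{schur}, and integrate out $W_1$ and $W_2$. Let $x_1,\dots,x_k$ be the first columns of $U$. Let $\Pi_a$ be the projection onto $\{x_1,\dots,x_{a-1}\}^\perp$, a space of dimension $m_a:=n-a+1$. Put $B_0:=(B_1+B_2)/2$ and $P_0:=(P_1-P_2)/2$. Taking absolute values gives
\begin{align}\label{KR}
|R_k|\le C\prod_{a=1}^k\frac{\tau^{-m_a}}{(m_a-1)!}\ \E_U\bigg[|\mathcal R|\prod_{a=1}^k\exp\Big(-\frac{|\Pi_a(B_0-z_a)x_a|^2-|P_0x_a|^2}\tau\Big)\bigg].
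\end{align}
Here
\[
\mathcal R:=\E_Z\prod_{a=1}^k\det(B_1'-z_a+\sqrt\tau Z)\,\overline{\det(B_2'-z_a+\sqrt\tau Z)},
\]
where $B_i'$ is the compression of $B_i$ to $\{x_1,\dots,x_k\}^\perp$ and $Z$ has standard Gaussian entries.

For a square matrix $E$, define $\mathcal M(E):=\max_{y\ge0}e^{-y/\tau}\det(|E|^2+y)$. Let $E$ be a compression of $B_i-z_a$, with $i\in\{0,1,2\}$, to a subspace of codimension at most $k$. The counting functions of the singular values of $E$ and of $B-z_a$ differ by at most $r+2k$. Therefore
\begin{align}\label{interlace}
\mathcal C^{-1}\le\frac{\det(|E|^2+y)}{\det(|B-z_a|^2+y)}\le\mathcal C\qquad\text{for }y_0\le y\le t.
\end{align}
For the same reason, and because $B$ is good, $\Tr(|E|^2+y_0)^{-1}>1/\tau$. The logarithm of $e^{-y/\tau}\det(|E|^2+y)$ is concave in $y$, so its maximum is attained in $[y_0,t]$. Hence $\mathcal M(E)\le\mathcal C\mathcal M_a$, where $\mathcal M_a:=\mathcal M(B-z_a)$. The maximum defining $\mathcal M_a$ is also attained at a point $y_a\in[y_0,t]$.

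We first bound $\mathcal R$. With $c_n:=1+1/n$, we have
\[
\det(|E|^2+\tau q)\le c_n^n\det(|E|^2+\tau q/c_n)\le e^{1+q/c_n}\mathcal M(E).
\]
By Lemma \ref{dual}, $\E|\det(E+\sqrt\tau Z)|^{2k}\le e^k(n+1)^{k^2}\mathcal M(E)^k$. H\"older's inequality then gives
\begin{align}\label{ferm}
|\mathcal R|\le\mathcal C\,n^{k^2}\prod_a\mathcal M_a .
\end{align}

Next, given $x_1,\dots,x_{a-1}$, the vector $x_a$ is uniform on the unit sphere of $\operatorname{Ran}\Pi_a$. The corresponding exponent in \eqref{KR} is $-x_a^*\mathcal Nx_a/\tau$, where $\mathcal N=|E|^2-\Pi_aP_0^*P_0\Pi_a$ and $E$ is the compression of $B_0-z_a$ to $\operatorname{Ran}\Pi_a$. Since $P_0$ has rank at most $r$ and $\|P_0\|^2\le y_a/2$, the matrix $\mathcal N+y_a$ is positive and
\[
\det(\mathcal N+y_a)\ge2^{-r}\det(|E|^2+y_a).
\]
Restrict the Gaussian integral $\int e^{-x^*(\mathcal N+y_a)x/\tau}dx=(\pi\tau)^{m_a}/\det(\mathcal N+y_a)$ to the unit ball, whose volume is $\pi^{m_a}/m_a!$. The integrand decreases along rays, so by \eqref{interlace},
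\begin{align}\label{bos}
\E_{x_a}e^{-x_a^*\mathcal Nx_a/\tau}\le\frac{m_a!\,\tau^{m_a}e^{y_a/\tau}}{\det(\mathcal N+y_a)}\le\mathcal C\,\frac{m_a!\,\tau^{m_a}}{\mathcal M_a}.
\end{align}
Insert \eqref{ferm} in \eqref{KR}, and apply \eqref{bos} for $a=k,\dots,1$. The factors $\mathcal M_a$ cancel, and we obtain $|R_k|\le\mathcal Cn^{k^2+k}$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{allorders}]
Let $K_0$ be given by Proposition \ref{compare} for $\mathfrak b=k^2+k+1$. Take $t=n^{-\delta}$, where $\delta>0$ is small in terms of $k$ and $K_0$. Apply Lemma \ref{reverse} with $K$ so large that $n^{k+2}t^K\le n^{-D}$. Up to an error $\bigO(n^{-D})$ in $\E F$, we may assume that $X=\sqrt{1-t}A+\sqrt tG$, where $A$ has the law $\E_1$. Moreover,
\begin{align}\label{kurt}
(1-t)^2\kk'=\kk+\bigO(n^{-D}).
\end{align}

Put $B=\sqrt{1-t}A$. By Lemma \ref{local}, we can fix $c_0$ such that $h_B\ge3$ on $D_\varrho$ with probability $1-\bigO(n^{-D-k})$, under both $\E_0$ and $\E_1$. Choose a net in $\overline{D_\varrho}$ with $\bigO(t^{-C})$ points, so fine that $h_B\ge2$ on the net implies that $B$ is good. Let $\Theta(A)$ be the product of $\vartheta(h_B(z))$ over the net, where $\vartheta$ is smooth and $\mathbf 1_{[3,\infty)}\le\vartheta\le\mathbf 1_{[2,\infty)}$. Then $|\partial^\alpha\Theta|\le C_\alpha t^{-C_\alpha}$.

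By Lemma \ref{kr} and the choice of $\delta$, the invariant function
\[
H(A):=\Theta(A)\,\E_GF(\sqrt{1-t}A+\sqrt tG)
\]
satisfies \eqref{tame} for $|\alpha|\le K_0$. We apply Proposition \ref{compare}, and remove $\Theta$ on both sides using \eqref{tails}. This gives
\[
\E F=\E\big[F(X)\,\psi(Y(A))\big]+\bigO(n^{-D}),\qquad\psi:=\varphi\Psi_1(1+n^{-1/2}Q),
\]
where, on the right-hand side, $A$ and $X=\sqrt{1-t}A+\sqrt tG$ are Ginibre matrices.

Condition on $\Lambda$. Outside an event whose probability is smaller than any power of $n$, we have $\|\Lambda\|\le2$ and $|\ell|\le n^\epsilon$. By Lemma \ref{wick}, we can then apply Lemma \ref{transfer}(b) to $Y-\mathfrak m(\ell)$ and to an independent $Z\sim\mathcal N(0,\Sigma)$. This yields \eqref{ao} with
\begin{align}\label{Phi}
\Phi(\ell)=\E_Z\Big[\psi(\mathfrak m(\ell)+Z)+\frac1n\sum_{2\le|\beta|\le m_0}q_\beta(\ell)\,\partial^\beta\psi(\mathfrak m(\ell)+Z)\Big],
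\end{align}
where the $q_\beta$ are bounded polynomials. By \eqref{means}, $\Phi$ is a regular function of $\ell$.

Let $(S',T')$ be the first two coordinates of $\mathfrak m(\ell)+Z$. This vector has the same mean and covariance as $(S,T)$. By Lemma \ref{gin}, $(\ell_{11},\ell_{22})$ is a sum of $n$ independent vectors whose centered $L^N$ norms are at most $(CN)^Cn^{-1/2}$. So the cumulants of order $m\ge3$ of $(\ell_{11},\ell_{22})$, and of $(S',T')$, are at most $(Cm)^{Cm}n^{1-m/2}$. In particular, $\ell$ and $(S',T')$ are light.

Also, $S'$ is the sum of an independent Gaussian variable and a rescaled, centered Gamma variable with parameter $n(n+1)/2$, and its variance is $1$. Hence \eqref{tails} holds for $(S',T')$ as well. By H\"older's inequality,
\begin{align}\label{Phisplit}
\Phi=\Phi_0+n^{-1/2}\Phi_1,\qquad\Phi_0(\ell):=\E_Z(\varphi\Psi_1)(S',T'),\qquad\E^{\mathrm G}|\partial^\beta\Phi_i(\ell)|\le C_\beta\quad(i=0,1).
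\end{align}
This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that the $f_i$ do not all vanish, so that $\theta\ge n^{-1}$. We work with formal variables $u_1,\dots,u_j$ modulo $u_i^2=0$, and write $u_I:=\prod_{i\in I}u_i$. Define
\[
\sum_{I\subset J}u_IF_I:=\frac{\exp\sum_iu_iL(f_i)}{\E^{\mathrm G}\exp\sum_iu_iL(f_i)}.
\]
Then $\kappa(L_J)-\kg(L_J)$ is the coefficient of $u_J$ in $\log\sum_Iu_I\E F_I$. Each $F_I$ is $\bigO(n^j)$ times a bulk observable of degree $j$. By Theorem \ref{allorders}, we have $\E F_I=\E^{\mathrm G}[F_I\Phi(\ell)]+\bigO(n^{-2})$.

Let $\ell^{(\beta)}$ be the list in which the $a$-th coordinate of $\ell$ is repeated $\beta_a$ times, and put
\[
\mathcal K(u,\zeta):=\sum_{I\ne\emptyset}u_I\sum_{\beta\ne0}\kg(L_I,\ell^{(\beta)})\frac{\zeta^\beta}{\beta!}.
\]
By the definition of cumulants, for every polynomial $q$,
\begin{align}\label{op}
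\sum_Iu_I\,\E^{\mathrm G}[F_Iq(\ell)]=\E^{\mathrm G}\big[(e^{\mathcal K(u,\partial)}q)(\ell)\big].
\end{align}
By \eqref{mixedbd}, the coefficient of $u_I\zeta^\beta$ in $e^{\mathcal K}$ is at most $(C|\beta|)^{C|\beta|}n^{j-|\beta|}$ for $1\le|\beta|\le n^{1/10}$. Hence Lemma \ref{transfer}(a) applies. It shows that \eqref{op} holds for $q=\Phi$, up to $\bigO(n^{-2})$, after truncating the series at a bounded order.

Again by \eqref{mixedbd}, the coefficients of $\mathcal K$ are $\bigO(\theta)$ for $|\beta|=1$ and $\bigO(\theta/n)$ for bounded $|\beta|\ge2$. Put
\[
\mu_a:=\sum_{I\ne\emptyset}u_I\,\kg\big(L_I,L(|z|^{2a})\big),\qquad a=1,2.
\]
The function $\Phi_0$ depends only on $\ell_{11}$ and $\ell_{22}$. It follows from \eqref{Phisplit} and \eqref{means} that the nonconstant coefficients of $\sum_Iu_I\E F_I$ agree, up to $\bigO(\theta n^{-1/2})$, with those of
\begin{align}\label{shift}
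\E\big[(e^{\mu_S\partial_S+\mu_T\partial_T}\varphi\Psi_1)(S',T')\big],\qquad\mu_S:=(1-t)\mu_1,\quad\mu_T:=(1-t)^2(\mu_2-2\mu_1).
\end{align}

In the Ginibre ensemble, $\E S=\E T=0$ and $\operatorname{Var}S=1$. Moreover $\operatorname{Var}T^\circ=2+\bigO(n^{-1})$ and $\E[ST^\circ]=0$. By \eqref{ST}, the covariance of $(S',T')$ is therefore $\operatorname{diag}(1,2)+\bigO(n^{-1/2})$. By Lemma \ref{transfer}(b), replacing $(S',T')$ by a centered Gaussian vector with covariance $\operatorname{diag}(1,2)$ changes the expectation of each derivative of $\varphi\Psi_1$ by $\bigO(n^{-1/2})$. For large $M'$, we may then also remove $\varphi$.

Each nonconstant coefficient in \eqref{shift} contains a factor $\bigO(\theta)$, so the total error is still $\bigO(\theta n^{-1/2})$. By \eqref{Psi}, the remaining Gaussian integral equals $\exp(\frac{\kk'}2(\mu_S^2+\mu_T))$. Using \eqref{kurt} and $F_\emptyset=1$, we find that
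\[
\log\sum_Iu_I\E F_I=\frac\kk2\big(\mu_2-2\mu_1+\mu_1^2\big)+\bigO(\theta n^{-1/2})
\]
coefficient by coefficient. The coefficient of $u_J$ gives \eqref{general}, and the bound on the square brackets follows from \eqref{mixedbd}.

Finally, by Lemma \ref{mixed}, the cumulants in the square brackets are $\bigO(\omega+n^{-1})$ whenever they contain at least two of the $f_i$. Those that contain only one satisfy
\[
\kg\big(L(f),L(|z|^2)\big)=-\frac1\pi\int f\,d^2z+\bigO(n^{-1}),
\]
\[
\kg\big(L(f),L(|z|^4-2|z|^2)\big)=\frac2\pi\int f(z)(1-2|z|^2)\,d^2z+\bigO(n^{-1}).
\]
Substituting these formulas in \eqref{general} gives \eqref{simple}.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AEK} J. Alt, L. Erd\H{o}s and T. Kr\"uger, Local inhomogeneous circular law, \emph{Ann. Appl. Probab.} \textbf{28} (2018).
\bibitem{CE} L. Charles and B. Estienne, Entanglement entropy and Berezin--Toeplitz operators, \emph{Comm. Math. Phys.} \textbf{376} (2020).
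\bibitem{Ch} C. Charlier, Asymptotics of determinants with a rotation-invariant weight and discontinuities along circles, \emph{Adv. Math.} \textbf{408} (2022).
\bibitem{CEK} G. Cipolloni, L. Erd\H{o}s and O. Kolupaiev, The eigenvalues of i.i.d.\ matrices are hyperuniform, arXiv:2602.17628.
\bibitem{CES} G. Cipolloni, L. Erd\H{o}s and D. Schr\"oder, Central limit theorem for linear eigenvalue statistics of non-Hermitian random matrices, \emph{Comm. Pure Appl. Math.} \textbf{76} (2023).
\bibitem{EGP} A. Edelman, A. Guionnet and S. P\'ech\'e, Beyond universality in random matrix theory, \emph{Ann. Appl. Probab.} \textbf{26} (2016).
\bibitem{EPRSY} L. Erd\H{o}s, S. P\'ech\'e, J. Ram\'irez, B. Schlein and H.-T. Yau, Bulk universality for Wigner matrices, \emph{Comm. Pure Appl. Math.} \textbf{63} (2010).
\bibitem{FL} M. Fenzl and G. Lambert, Precise deviations for disk counting statistics of invariant determinantal processes, \emph{Int. Math. Res. Not.} (2022).
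\bibitem{Gr} J. Grela, Diffusion method in random matrix theory, \emph{J. Phys. A} \textbf{49} (2016).
\bibitem{HKPV} J. B. Hough, M. Krishnapur, Y. Peres and B. Vir\'ag, \emph{Zeros of Gaussian Analytic Functions and Determinantal Point Processes}, Amer. Math. Soc., 2009.
\bibitem{LR} R. Lachi\`eze-Rey, From smooth to discontinuous kernels: a variance transfer principle for hyperuniform processes, arXiv:2606.22940.
\bibitem{Letal} B. Lacroix-A-Chez-Toine et al., Intermediate deviation regime for the full eigenvalue statistics in the complex Ginibre ensemble, \emph{Phys. Rev. E} \textbf{100} (2019).
\bibitem{MO} A. Maltsev and M. Osman, Bulk universality for complex non-Hermitian matrices with independent and identically distributed entries, arXiv:2310.11429.
\bibitem{MMO} J. Marzo, L. D. Molag and J. Ortega-Cerd\`a, Universality for fluctuations of counting statistics of random normal matrices, arXiv:2508.04386.
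\bibitem{RV} B. Rider and B. Vir\'ag, The noise in the circular law and the Gaussian free field, \emph{Int. Math. Res. Not.} (2007).
\bibitem{TV} T. Tao and V. Vu, Random matrices: universality of local spectral statistics of non-Hermitian matrices, \emph{Ann. Probab.} \textbf{43} (2015).
\end{thebibliography}
\end{document}
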